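\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Spherical space forms at infinity]{Spherical space forms at infinity of manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

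\begin{document}

\begin{abstract}
Let $\Gamma\subset SO(n)$, $n\ge3$, be a finite group acting freely on $S^{n-1}$. For every sufficiently small $\delta>0$, we construct a complete $n$-manifold with nonnegative Ricci curvature which is isometric, outside a compact set, to the cone over $S^{n-1}_\delta/\Gamma$. This settles in every dimension a question which Bru\`e, Pigati and Semola asked, and Zhou answered, for $n=4$. We obtain it from a general theorem on fixed-point-free circle actions, proved by resolving the singularities of the associated disk orbibundle within positive Ricci curvature. The theorem also applies to every closed Sasakian manifold of positive Ricci curvature.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a complete $n$-dimensional Riemannian manifold with $\Ric\ge0$ and Euclidean volume growth. By a theorem of Cheeger and Colding \cite{CC}, every tangent cone of $M$ at infinity is a metric cone. Such cones are basic examples of \emph{non-collapsed Ricci limit spaces}, that is, of Gromov--Hausdorff limits of complete $n$-manifolds with uniform lower bounds on the Ricci curvature and on the volume of a unit ball. It is an open problem to decide which closed manifolds can be their cross-sections, see \cite[Section 1]{R}.

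For $n=4$, Bru\`e, Pigati and Semola \cite{BPS} proved that every cross-section is homeomorphic to a spherical space form, and they asked whether every spherical space form appears \cite[Question 1.15]{BPS}. Zhou \cite{Z} showed that it does, by constructing metrics on the minimal resolutions of $\C^2/\Gamma$.

In higher dimensions, only special space forms were known to appear. Joyce \cite{J} constructed Ricci-flat examples when $\C^d/\Gamma$ has a K\"ahler crepant resolution, which often fails to exist for $d\ge3$. Reiser \cite{R} treated principal circle bundles over Ricci-positive manifolds and certain homogeneous spaces. His examples include the lens spaces $L(p;1,\dots,1)$ and the quotients of $S^{4d-1}$ by binary dihedral groups acting by scalars. These constructions do not cover a general lens space, even in dimension five.

Our aim is to treat all spherical space forms. Let us say that a closed connected Riemannian manifold $(N,g)$ \emph{occurs at infinity} if there is a complete smooth manifold with $\Ric\ge0$ in which the complement of a compact set is isometric to
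\[
\bigl((R,\infty)\times N,\ d\rho^2+\rho^2g\bigr)
\]
for some $R>0$. In this case the cone over $(N,g)$ is a non-collapsed Ricci limit space, and $(N,g)$ is Ricci closable in the sense of Colding and Naber \cite{CN}. We write $S^{n-1}_\delta$ for the round sphere of radius $\delta$.

\begin{theorem}\label{thm-spaceform}
Let $n\ge3$ and let $\Gamma\subset O(n)$ be a finite group acting freely on $S^{n-1}$. If $\Gamma\subset SO(n)$, then $S^{n-1}_\delta/\Gamma$ occurs at infinity for every sufficiently small $\delta>0$. Otherwise it does not occur at infinity for any $\delta$.
\end{theorem}

The feature of an odd-dimensional space form that we use is its Hopf action. More generally, let $(N,g)$ be a closed connected Riemannian manifold with an effective isometric $S^1$-action without fixed points, and let $U$ be the unit vector field along the orbits. We consider the curvature condition
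\begin{equation}\label{eq-H}
\Ric(v,v)>\max\{0,\ R(v,U,U,v)\}\qquad\text{for every }v\ne0,
\end{equation}
where $R(v,U,U,v)=\sec(v,U)\,|v\wedge U|^2$. It holds, for instance, if $\dim N\ge3$ and $g$ has positive sectional curvature. We call the action \emph{admissible} if one of the following holds.
\begin{enumerate}
\item[(a)] For some $j$, the bundle $TN\oplus\R^j$ has an invariant complex structure over an invariant neighborhood of the union of the exceptional orbits.
\item[(b)] Every isotropy group has odd order.
\end{enumerate}
The exceptional orbits need not be isolated. Most of the work goes into the following statement.

\begin{proposition}\label{prop-bound}
Suppose that $(N,g)$ has an admissible $S^1$-action satisfying \eqref{eq-H}. Then $N$ is the strictly convex boundary of a compact manifold with $\Ric>0$, and the induced metric on $N$ is joined to $g$ by a path of metrics with $\Ric>0$.
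\end{proposition}

From this we deduce the general form of our result.

\begin{theorem}\label{thm-main}
Suppose that $(N,g)$ has an admissible $S^1$-action satisfying \eqref{eq-H}. Let $g'$ be any metric joined to $g$ by a path of metrics with $\Ric>0$. Then $(N,\delta^2g')$ occurs at infinity for every sufficiently small $\delta>0$.
\end{theorem}

Besides Theorem \ref{thm-spaceform}, this has the following consequences. The first one applies to all Sasaki--Einstein manifolds, with no assumption on resolutions or smoothings of their cones.

\begin{corollary}\label{cor-examples}
In each of the following cases, $(N,\delta^2g)$ occurs at infinity for every sufficiently small $\delta>0$.
\begin{enumerate}
\item $(N,g)$ is a closed connected Sasakian manifold with $\Ric>0$.
\item $(N,g)$ is a closed connected manifold of odd dimension at least three with positive sectional curvature, and it has an isometric $S^1$-action with no fixed point and finitely many exceptional orbits.
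\item $N=\Gamma\backslash K$, where $K$ is a compact connected semisimple Lie group with a bi-invariant metric and $\Gamma$ is a finite subgroup.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor-orbifold}
Every closed connected Riemannian orbifold of even dimension $n\ge4$ with isolated singularities is bi-Lipschitz homeomorphic to a non-collapsed limit of closed $n$-manifolds with a uniform lower Ricci curvature bound.
\end{corollary}

Let us describe the proof. The manifold $N$ bounds a disk orbibundle over $D=N/S^1$, with cyclic singularities at the exceptional orbits. Weighted blow-ups lower the orders of these singularities, as in Fujiki's resolution \cite{Fu}. The difficulty is that a blow-up comes with a Ricci-positive metric only for a cone whose link has \emph{small} volume, whereas the links of an orbifold are round of radius one. We therefore begin with a very small cone angle $2\pi/k$ along $D$. All singular strata lie in $D$, so all their links now have small volume. We then open the angle to $2\pi/l$ in an extremely thin neighborhood of $D$, which hardly changes these volumes. After this, the links of the deepest stratum can be deformed at constant volume to small round links, and filled. If $l$ is still large, the argument can be repeated.

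\begin{remark}
Zhou \cite{Z} also uses an induction on the order of a cyclic singularity, together with edge singularities along exceptional curves. In his setting the quotient singularities are isolated at every stage. In higher dimensions, weighted blow-ups produce nested singular strata of positive dimension, even for lens spaces. The deformation of links at constant volume is due to Colding and Naber, who used it to pass between a cone with a small codimension-two angle and a cone over a small round sphere \cite[Section 3]{CN}. We also use Perelman's gluing theorem \cite{P} and Cheeger's quotient construction \cite{Ch}. Our method does not determine the largest possible $\delta$.
\end{remark}

Section \ref{sec-edge} introduces the orbifolds on which the induction runs and shows how to open their cone angle. Section \ref{sec-fill} treats fillings of cones and constructs the local model. Proposition \ref{prop-bound} and Theorem \ref{thm-main} are proved in Section \ref{sec-proof}, and Theorem \ref{thm-spaceform} and the corollaries in Section \ref{sec-app}.

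\section{Edge orbifolds}\label{sec-edge}

All orbifolds are effective, and tensors on them are smooth in uniformizing charts. A Lie group acts on an orbifold by diffeomorphisms whose local lifts to the charts depend smoothly on the group element. The second fundamental form $\II$ of a boundary is taken with respect to the outward normal, with the sign for which a Euclidean ball has $\II>0$. We denote the closed unit disk in $\C$ by $\DD$.

\begin{definition}\label{def-edge}
Let $k\ge1$. A \emph{$k$-edge orbifold} is a compact $n$-orbifold $X$, possibly with boundary, together with an $S^1$-action with generator $\xi$ and a compact set $D$ in the interior of $X$, with the following properties. The complement $X\setminus D$ is a manifold. Every $o\in D$ is the center of a chart, modelled on $(\R^{n-2}\times\C)/\Z_{pk}$, in which
\begin{itemize}
\item the group is generated by $(x,w)\mapsto(Ax,e^{2\pi i/(pk)}w)$, where $A\in O(n-2)$ has order exactly $p$, and
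\item $D=\{w=0\}$ and $\xi=\partial_\vartheta$, where $w=re^{i\vartheta/k}$.
\end{itemize}
We call $p=p(o)$ the \emph{order} of $o$, and the largest order the \emph{height} of $X$.
\end{definition}

We regard $D$ as an orbifold with charts $\R^{n-2}/\langle A\rangle$. We call $X$ \emph{admissible} if either (a) some $TD\oplus\R^j$ has a complex structure near the set of points of order greater than one, or (b) all orders are odd. Note that a $1$-edge orbifold of height one is a manifold.

In the coordinates $(x,r,\vartheta)$, with $\vartheta$ taken modulo $2\pi$, the remaining identification is $(x,r,\vartheta)\sim(Ax,r,\vartheta+2\pi/p)$, which does not involve $k$. So for any $l\ge1$ we may use $re^{i\vartheta/l}$ in place of $w$. These new charts are compatible, because a $\xi$-equivariant change of coordinates has the form $(x,r,\vartheta)\mapsto(x',ra,\vartheta+b)$, where $x'$, $a>0$ and $b$ are smooth functions of $(x,r^2)$. We obtain an $l$-edge orbifold $X(l)$ with the same orbifold $D$ and the same manifold $X\setminus D$.

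Our examples come from the following form of Cheeger's construction \cite{Ch}.

\begin{lemma}\label{lem-disk}
Let $(N,g)$ be a closed Riemannian orbifold with an isometric $S^1$-action whose generator vanishes nowhere and which satisfies \eqref{eq-H}. For $k\ge1$, let
\[
Y=(N\times\DD)/S^1,\qquad \zeta\cdot(x,w)=(\zeta^{-k}\cdot x,\zeta w),
\]
and identify $N$ with $\partial Y$ by $x\mapsto[x,1]$. Then $Y$ has a metric with $\Ric>0$ and $\II>0$ whose boundary metric is joined to $g$ by a path of metrics with $\Ric>0$. All these metrics are invariant under the isometries of $g$ which commute with the action.
\end{lemma}

\begin{proof}
Give $\DD$ the metric of a unit hemisphere, and give $Y$ the quotient of the product metric. Let $V=(V_1,V_2)$ generate the action on $N\times\DD$, and put $\lambda=|V_1|^2/|V|^2\in(0,1]$. For a nonzero horizontal vector $e=(v,v')$, O'Neill's formula and \eqref{eq-H} give
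\begin{align*}
\Ric_Y(e,e)&\ge\Ric_{N\times\DD}(e,e)-\frac{R_{N\times\DD}(e,V,V,e)}{|V|^2}\\
&\ge\Ric_N(v,v)-\lambda R_N(v,U,U,v)+\lambda|v'|^2>0.
\end{align*}
The boundary is totally geodesic, by the reflection symmetry of the double. Multiply the metric by $e^{-2\eta f}$, where $f\ge0$ is the height function of the hemisphere and $\eta>0$ is small. This makes $\II>0$ and preserves both $\Ric>0$ and the boundary metric.

The boundary metric is the case $R=1$ of the quotient metric $g_R$ on $(N\times S^1_R)/S^1$, where $S^1_R$ is the circle of radius $R$. If $\xi^\flat$ is dual to the generator $\xi$ of the action on $N$, then
\[
g_R=g-\frac{k^2\,\xi^\flat\otimes\xi^\flat}{R^2+k^2|\xi|^2}.
\]
This is a smooth path in the parameter $R^{-2}\in[0,1]$ starting at $g$. A nonzero horizontal vector $(v,v')$ of $N\times S^1_R$ has $v\neq0$, so the estimate above, without its last term, shows that $\Ric(g_R)>0$. The invariance is clear.
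\end{proof}

Next we transfer metrics from $X$ to $X(l)$ for $l\le k$. A \emph{defining function} is a $\xi$-invariant function $t\ge0$ with zero set $D$ such that $t^2$ is smooth and its Hessian is nondegenerate in the directions normal to $D$. Squares of defining functions can be patched by an invariant partition of unity.

\begin{lemma}\label{lem-open}
Let $l\le k$. There are smooth functions $\psi_\eps:[0,\infty)\to[0,\log(k/l)]$ for $0<\eps<1/4$, equal to $\log(k/l)$ near $0$ and to $0$ on $[\eps,\infty)$, with the following property.

Let $g$ be an invariant metric and $t$ a defining function on an invariant open subset of a $k$-edge orbifold $X$. Suppose that $\Ric(g)\ge\kappa g$ on a compact subset $K$. Let $g^\eps$ be obtained from $g$ by multiplying the length of $\xi$ by $e^{\psi_\eps(t)}$, keeping $\xi^\perp$ and the metric on it unchanged. Then, for small $\eps$, the metric $g^\eps$ is smooth on $X(l)$ near $K$, and
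\[
\Ric(g^\eps)\ge(\kappa-C\eps)\,g^\eps\quad\text{on }K,
\]
where $C$ does not depend on $\eps$.
\end{lemma}

\begin{proof}
We first find a smooth function $f$ with compact support in $(0,\eps)$ such that
\begin{equation}\label{eq-f}
0\le f\le\eps,\qquad tf'+\tfrac12f\ge-\eps t^2,\qquad\int_0^\infty f(t)\,\frac{dt}t=\log\frac kl.
\end{equation}
Let $f_0(t)=f_1(t)(1+t)^{-1/2}$, where $f_1$ is a nondecreasing function with values in $[0,1]$ which vanishes near $0$ and reaches $1$ so early that $\int_0^\infty f_0\,dt/t>\eps^{-1}\log(k/l)$. Since $t^{1/2}f_0$ is nondecreasing, we have $tf_0'+\frac12f_0\ge0$. Take a cutoff function $\chi$ which equals $1$ on $[0,\eps/2]$ and is supported in $[0,\eps)$, and put $f(t)=\lambda\chi(t)f_0(t/\tau)$. For small $\tau$ there is $\lambda\in[0,\eps]$ giving the required integral. The term $\lambda t\chi'(t)f_0(t/\tau)$ is supported in $[\eps/2,\eps]$ and tends to zero with $\tau$. Hence \eqref{eq-f} holds for small $\tau$. Define $\psi=\psi_\eps$ by $\psi'=-f/t$ and $\psi(\eps)=0$.

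For small $\eps$, the metric changes near $K$ only within finitely many Fermi coordinate charts about $D$. In such a chart, invariance gives $g=\bar g+\varphi^2\theta^2$, where
\[
\bar g=dr^2+h(x,r^2),\qquad\varphi=\frac rk\,\mu(x,r^2),\qquad\theta=d\vartheta+\sum_ia_i(x,r^2)\,dx_i.
\]
Here $h$ is a metric in the $x$-directions, $h$, $\mu$ and $a_i$ are smooth, and $\mu(x,0)=1$. Conversely, every expression of this form is smooth in the coordinates $(x,re^{i\vartheta/k})$. The metric $g^\eps$ is obtained by replacing $\varphi$ with $\tilde\varphi=e^{\psi(t)}\varphi$, which equals $r\mu/l$ near $r=0$. So $g^\eps$ is smooth on $X(l)$.

It suffices to estimate the curvature for $0<t<\eps$. Let $\Omega=d\theta$, let $U=\xi/\varphi$, and let $v\in\ker\theta$. With derivatives and norms taken in $\bar g$, the submersion formulas \cite[9.36]{Be} read
\begin{equation}\label{eq-KK}
\begin{aligned}
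\Ric(v,v)&=\Ric_{\bar g}(v,v)-\frac{\Hess\varphi(v,v)}\varphi-\frac{\varphi^2}2|i_v\Omega|^2,\\
\Ric(U,U)&=-\frac{\Delta\varphi}\varphi+\frac{\varphi^2}4\,\Omega_{ij}\Omega^{ij},\\
\Ric(v,U)&=\frac\varphi2\,v^i\nabla^j\Omega_{ij}+\frac32\,\Omega(v,\nabla\varphi).
\end{aligned}
\end{equation}
The same formulas hold for $g^\eps$ with $\tilde\varphi$ in place of $\varphi$. All $O$-terms below are uniform in $\eps$. The tensors $\Omega$ and $\nabla\Omega$ are bounded, and $i_{\partial_r}\Omega=O(t)$. The quotient $t/r$ is a smooth positive function of $(x,r^2)$. Hence $\tilde\varphi=O(t)$ and
\[
\nabla\tilde\varphi=e^\psi\Bigl(\nabla\varphi-f\,\frac\varphi t\,\nabla t\Bigr)=O(1)\,\partial_r+O(t),
\]
and the same bounds hold for $\varphi$. So every term of \eqref{eq-KK} containing $\Omega$ is $O(t)=O(\eps)$ for both metrics. The remaining terms change by the tensor
\[
T=\frac{\Hess\varphi}\varphi-\frac{\Hess\tilde\varphi}{\tilde\varphi}
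=\frac{tf'+f-f^2}{t^2}\,dt^2+\frac ft\Bigl(\Hess t+2\,dt\cdot d\log\frac\varphi t\Bigr)
\]
on $\ker\theta$, and by $\tr T$ in the direction of $\xi$. Since $\Hess r=O(r)$ and $t/r$ is smooth and positive, the last bracket equals $dt\cdot\omega+O(t)$ for a bounded one-form $\omega$. By \eqref{eq-f} and $f\le1/4$, every unit vector $v$ satisfies
\[
T(v,v)\ge f\Bigl(\frac{dt(v)^2}{4t^2}+\frac{dt(v)}t\,\omega(v)\Bigr)-O(\eps)\ge-f\,\omega(v)^2-O(\eps)\ge-O(\eps).
\]
It follows that $\tr T\ge-O(\eps)$ as well, and the lemma is proved.
\end{proof}

\section{Fillings of cones}\label{sec-fill}

We begin with two known constructions. Since we need them equivariantly and on orbifolds, we include proofs. For a metric $d\rho^2+h_\rho$, put $S=\frac12h_\rho^{-1}h_\rho'$ and $H=\tr S$. Then
\begin{equation}\label{eq-cyl}
\begin{gathered}
\Ric(\partial_\rho,\partial_\rho)=-H'-\tr S^2,\qquad\Ric(\partial_\rho,\cdot)=\dv S-dH,\\
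\Ric^{\mathrm{tan}}=\Ric(h_\rho)-S'-HS,
\end{gathered}
\end{equation}
where the second formula is evaluated on vectors tangent to the slices and the third is an identity of endomorphisms.

\begin{lemma}[Perelman \cite{P}]\label{lem-glue}
Let two Riemannian orbifolds be glued by an isometry of compact boundary components, near which $\Ric>0$. If the sum $P$ of the two second fundamental forms is positive definite, then the metric can be smoothed in an arbitrarily small neighborhood of the seam, keeping $\Ric>0$ there. If the data are invariant under a compact Lie group, so is the smoothing.
\end{lemma}

\begin{proof}
Near the seam the metric is $d\rho^2+h_\rho$, where $h_\rho$ is continuous, is smooth on either side of $0$, and satisfies $h'_{0-}-h'_{0+}=2P$. Convolve $h_\rho$ in the variable $\rho$ with $\chi_\eta(\rho)=\eta^{-1}\chi(\rho/\eta)$, where $\chi$ is a mollifier which is positive exactly on $(-1,1)$. By \eqref{eq-cyl}, the new Ricci tensor is
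\[
\chi_\eta(\rho)\bigl(P+(\tr P)\,d\rho^2\bigr)+E_\eta,
\]
where $E_\eta$ is bounded independently of $\eta$. It is therefore positive wherever $\chi_\eta\ge\Lambda$, for a fixed large $\Lambda$. At the other points $\chi(\rho/\eta)<\Lambda\eta$, so all but $o(1)$ of the mass in the convolution comes from the same side of the seam as $\rho$. There $E_\eta$ is uniformly close to the original Ricci tensor as $\eta\to0$, and the first term is nonnegative. Finally, we return to $h_\rho$ by a cutoff at a fixed small distance from the seam, where the convolutions converge smoothly.
\end{proof}

\begin{definition}
Let $G$ be a compact Lie group and let $Y$ be a compact $G$-orbifold whose boundary $L$ is connected and of dimension $m\ge2$. We say that $Y$ \emph{fills} an invariant metric $h$ on $L$ if $Y$ has an invariant metric with $\Ric>0$, with boundary metric $h$, and with $\II>h$.
\end{definition}

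The first part of the next lemma is a version of \cite[Lemma 2.1]{CN}. For the last part, compare \cite[Lemma 3.1]{R}.

\begin{lemma}\label{lem-neck}
Let $Y$ and $L$ be as above.
\begin{enumerate}
\item Let $h_\sigma$, $0\le\sigma\le1$, be a smooth path of invariant metrics on $L$ with constant volume and $\Ric(h_\sigma)>(m-1)h_\sigma$. If $Y$ fills $h_0$, then it fills $h_1$.
\item Suppose that $Y$ has an invariant metric with $\Ric>0$ and $\II>0$ whose boundary metric is joined to $h$ by a path of invariant metrics with $\Ric>0$. Then $Y$ fills $\delta^2h$ for every sufficiently small $\delta>0$.
\item If $Y$ is a manifold which fills $h$, and $\Ric(h)>(m-1)h$, then $(L,h)$ occurs at infinity.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $B=\frac12h_\sigma^{-1}\partial_\sigma h_\sigma$. Since the volume is constant, the equation $\Delta_{h_\sigma}f_\sigma=-\tr B$ has a unique solution of mean zero. Pull $h_\sigma$ back by the flow of $\nabla f_\sigma$. This equivariant isotopy can be absorbed in a collar of $Y$, and it makes the volume form independent of $\sigma$. So we may assume that $\tr B=0$.

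Choose $a>1$ such that $\Ric(h_\sigma)>(m-1)a^2h_\sigma$ for all $\sigma$, and such that $\II>ah_0$ for the given filling. For small $\eta>0$, put $\alpha=\eta^{3/2}$ and consider
\[
d\rho^2+W(\rho)^2h_{\eta\log\rho},\qquad W(\rho)=a\rho^{1-\alpha},\qquad1\le\rho\le e^{1/\eta}.
\]
Here $\rho S=(1-\alpha)I+\eta B$ and $ae^{-\sqrt\eta}\le W/\rho\le a$. By \eqref{eq-cyl}, for unit vectors $e$ tangent to $L$,
\begin{gather*}
\rho^2\Ric(\partial_\rho,\partial_\rho)=m\alpha(1-\alpha)-\eta^2\tr B^2,\\
\rho^2\Ric(\partial_\rho,e)=O(\eta),\qquad\rho^2\Ric(e,e)\ge c_0-O(\eta),
\end{gather*}
where $c_0>0$ is independent of $\eta$. Since $\eta^2=o(\alpha)$, we get $\Ric>0$ for small $\eta$.

Multiply lengths in $Y$ by $a$. Its boundary metric becomes $a^2h_0$, and its principal curvatures remain greater than $1$. Since $S=I+O(\eta)$ at $\rho=1$, Lemma \ref{lem-glue} allows us to attach the cylinder to $Y$. Now divide lengths by $W(e^{1/\eta})$. The new boundary has metric $h_1$ and principal curvatures $ae^{-\sqrt\eta}(1+O(\eta))>1$.

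(2) Rescale every metric of the path to have volume $\Vol(\delta^2h)$. For small $\delta$, the rescaled path has $\Ric>m-1$, and a rescaling of the given metric on $Y$ fills its initial metric. Apply (1).

(3) Attach $[0,\infty)\times L$ with the metric $d\rho^2+W^2h$, where $W(0)=1$, $W''<0$ on $[0,1)$, and $W'=1$ on $[1,\infty)$. If $W'(0)$ is close enough to $1$, this metric has $\Ric\ge0$, with $\Ric>0$ near $\rho=0$, and Lemma \ref{lem-glue} applies.
\end{proof}

We now construct the local model. Fix integers $p>1$, $c\ge1$ and $q_1,\dots,q_c$ with
\begin{equation}\label{eq-weights}
0<q_j<p,\qquad\gcd(p,q_1,\dots,q_c)=1,
\end{equation}
and put $m=2c+1$. For $z\in\C^c$, write $\zeta^qz=(\zeta^{q_1}z_1,\dots,\zeta^{q_c}z_c)$. Let $S^1$ act on $\C^c\times\C$ by $\zeta\cdot(z,w)=(\zeta^{kq}z,\zeta w)$, and divide by the subgroup $\Z_{pk}$ to obtain
\[
V_k=\C^{c+1}/\Z_{pk},\qquad L_k=S^m/\Z_{pk}.
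\]
With $w=re^{i\vartheta/k}$ and $\xi=\partial_\vartheta$, the link $L_k$ is a $k$-edge orbifold, and $L_k(l)=L_l$. Let $G_0$ be the centralizer in $U(c)$ of $A=\operatorname{diag}(e^{2\pi iq_j/p})$. The group
\[
G=(G_0\times S^1)/\langle(A,e^{2\pi i/p})\rangle,
\]
in which $S^1$ translates $\vartheta$, acts on every $V_k$ and $L_k$. It also acts, through the first factor, on the weighted blow-up
\begin{equation}\label{eq-Y}
Y_l=(S^m\times\DD)/S^1,\qquad\zeta\cdot(z,w,y)=(\zeta^{lq}z,\zeta w,\zeta^{-pl}y),
\end{equation}
whose boundary is $L_l$.

\begin{proposition}\label{prop-model}
For every $l\ge1$ there is $k_0=k_0(p,q,l)\ge l$ such that the following holds for $k\ge k_0$. Let $h_\eps$ be the metric on $L_l$ obtained from the round metric of $L_k$ by Lemma \ref{lem-open} with $t=|w|$, and let $a_\eps=1-\sqrt\eps$. Then for all sufficiently small $\eps$,
\[
\Ric(a_\eps^2h_\eps)>(m-1)\,a_\eps^2h_\eps,
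\]
and the $G$-orbifold $Y_l$ fills $a_\eps^2h_\eps$.
\end{proposition}

\begin{proof}
Since $m\ge3$, the round metric of $L_l$ satisfies \eqref{eq-H} for the weighted action of $S^1/\Z_{pl}$, and $Y_l$ is the corresponding orbifold of Lemma \ref{lem-disk} with $k=1$. By Lemma \ref{lem-neck}(2), there is $\delta_0>0$ such that $Y_l$ fills the round metric of radius $\delta$ for every $\delta<\delta_0$. Choose $k_0\ge l$ with $l/k_0<\delta_0^m$.

Write $|w|=\sin\beta$ with $0\le\beta\le\pi/2$, and consider the $G$-invariant metrics
\[
h[B]=d\beta^2+\cos^2\!\beta\;g_{S^{m-2}}+B(\beta)^2d\vartheta^2.
\]
The eigenvalues of the Ricci tensor of $h[B]$ are
\[
m-2-\frac{B''}B,\qquad m-2+\frac{B'}B\tan\beta,\qquad-\frac{B''}B+(m-2)\frac{B'}B\tan\beta.
\]
Thus the condition $\Ric\ge\kappa$ is a system of \emph{linear} inequalities in $B$. We have $h_\eps=h[B_0]$, and the round metric of $L_l$ is $h[B_1]$, where
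\[
B_0=\frac{e^{\psi_\eps(\sin\beta)}}k\sin\beta\ \le\ \frac1l\sin\beta=B_1.
\]
Let $B_\sigma=(1-\sigma)B_0+\sigma B_1$. It equals $B_1$ near $\beta=0$ and is a constant multiple of $\sin\beta$ near $\beta=\pi/2$, so $h[B_\sigma]$ is smooth on $L_l$. By Lemma \ref{lem-open} and linearity, for small $\eps$ all these metrics satisfy
\[
\Ric\ge m-1-C\eps>(m-1)a_\eps^2.
\]
Their volumes are nondecreasing in $\sigma$. So we can rescale each of them to the volume of $a_\eps^2h_\eps$, multiplying lengths by a factor at most $a_\eps$. The resulting path has constant volume and $\Ric>m-1$. It joins $a_\eps^2h_\eps$ to the round metric of radius $\delta$, where
\[
\delta^m=a_\eps^m\,\frac{\Vol(h[B_0])}{\Vol(h[B_1])}\longrightarrow\frac lk<\delta_0^m\qquad\text{as }\eps\to0.
\]
Lemma \ref{lem-neck}(1), applied to the reversed path, finishes the proof.
\end{proof}

\section{Proofs of Proposition \ref{prop-bound} and Theorem \ref{thm-main}}\label{sec-proof}

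The model of Proposition \ref{prop-model} has to be inserted along a stratum which may have positive dimension. The curvature of $h_\eps$ is unbounded as $\eps\to0$, so we need an estimate that does not depend on the curvature of the fiber.

Let $P\to Z$ be a principal $G$-bundle with a connection over a closed Riemannian manifold $(Z,g_Z)$, and fix a basis of the Lie algebra of $G$. For a $G$-orbifold $F$ with an invariant metric $g_F$, we denote by $g_Z\oplus g_F$ the connection metric on $P\times_GF$.

\begin{lemma}\label{lem-bundle}
There is a constant $C_0$, independent of $(F,g_F)$, such that
\[
\Ric(g_Z\oplus g_F)\ge\bigl(0\oplus\Ric(g_F)\bigr)-C_0\,(g_Z\oplus g_F)
\]
wherever the Killing fields $K_a$ on $F$ given by the basis have length at most $1$. Moreover, $\Hess u=0\oplus\Hess_Fu$ for every $G$-invariant function $u$ on $F$.
\end{lemma}

\begin{proof}
The projection to $Z$ is a Riemannian submersion with totally geodesic fibers \cite[9.59]{Be}. Its integrability tensor is $\mathcal A_ve=-\frac12\sum_a\Omega^a(v,e)K_a$ for horizontal $v$ and $e$, where $\Omega$ is the curvature of the connection. We use \cite[9.36]{Be}. The vertical Ricci curvature is at least $\Ric(g_F)$. The horizontal one is $\Ric_Z(v,v)-2\sum_i|\mathcal A_ve_i|^2$, where the $e_i$ form a horizontal orthonormal basis. The mixed one, on $v$ and a vertical vector $V$, is $\pm\frac12\sum_a(d_\nabla^*\Omega)^a(v)\,g_F(K_a,V)$. This gives the estimate.

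For the Hessian, note that $du$ vanishes on horizontal vectors and on the $K_a$, hence on $\nabla_ve$. It also vanishes on $\nabla_Vv$, which is horizontal because the fibers are totally geodesic. For the same reason the vertical part of the Hessian is $\Hess_Fu$.
\end{proof}

We also recall that in dimension $n$ one has $\Ric(e^{-2u}g)=\Ric(g)+Q_g(u)$, where
\begin{equation}\label{eq-conf}
Q_g(u)=(n-2)(\Hess u+du^2)+\bigl(\Delta u-(n-2)|du|^2\bigr)g.
\end{equation}
The second fundamental form of a boundary with outward unit normal $\mathbf n$ becomes $e^{-u}(\II-(\partial_{\mathbf n}u)\,g)$.

\begin{proposition}\label{prop-resolve}
For all $n$ and $p$ there is an integer $k(n,p)$ with the following property. Let $X$ be an $n$-dimensional admissible $k$-edge orbifold of height at most $p$, where $k\ge k(n,p)$, and let $g$ be an invariant metric on $X$ with $\Ric>0$. Then there is a compact manifold with $\Ric>0$ whose boundary has a neighborhood isometric to a neighborhood of $\partial X$.
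\end{proposition}

\begin{proof}
We argue by induction on $p$. For $p=1$ we take $k(n,1)=1$ and apply Lemma \ref{lem-open} with $l=1$ and $K=X$.

Let $p>1$ and put $l=k(n,p-1)$. There are finitely many $q$ satisfying \eqref{eq-weights} with $2c\le n-2$. Choose $k(n,p)\ge l$ at least as large as all the corresponding numbers $k_0(p,q,l)$. We may assume that $X$ has height exactly $p$. It suffices to construct an admissible $l$-edge orbifold $X'$ of height less than $p$, with an invariant Ricci-positive metric which agrees with $g$ near the boundary.

The points of order $p$ form a closed manifold $Z\subset D$, given in a chart centered on it by $Ax=x$, $w=0$. We treat its components simultaneously, and write as if $Z$ were connected. Let $\nu$ be the normal bundle of $Z$ in $D$. In case (a) of admissibility, we may assume that the complex structure $J$ is orthogonal. It commutes with $A$, so it makes $\nu$ Hermitian. In case (b), exactly one of $q$ and $p-q$ is odd for each $0<q<p$. We then give $\nu$ the complex structure for which $A$ is complex linear with eigenvalues of the form $e^{2\pi iq/p}$, where $0<q<p$ is odd.

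In both cases $A$ acts on $\nu$ with eigenvalues $e^{2\pi iq_j/p}$ satisfying \eqref{eq-weights}. In particular, $n\ge4$. The adapted unitary normal frames of $Z$, taken modulo the isotropy group, form a principal $G$-bundle $P\to Z$. The normal exponential map identifies a neighborhood of $Z$ with a neighborhood of the zero section of $P\times_GV_k$, in which $D=\{w=0\}$ and $\xi=\partial_\vartheta$. Let $\rho$ be the distance from $Z$ and let $g_Z$ be the induced metric. Fix a connection on $P$, and normalize the basis in Lemma \ref{lem-bundle} so that its Killing fields have length at most $1$ on the round $L_l$.

We will choose five small parameters, in the order $\rho_0$, $\tau$, $s$, $\eps$, $s_1$. Let $\chi$ be a cutoff function equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$.

\medskip
\emph{Step 1: a standard form near $Z$.} Let $g_0=g_Z\oplus g_{\mathrm{flat}}$ on $P\times_GV_k$, and put
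\[
g_s=g+\chi(\rho/s)(g_0-g).
\]
The smooth metrics $g$ and $g_0$ agree at the points of $Z$. So in charts, uniformly in $s$, we have $g_s-g_0=O(\rho)$, $\partial g_s=O(1)$ and $\partial^2g_s=O(1/\rho)$. Consequently, for the metric $g_s$,
\[
\Ric=O(1/\rho),\qquad|d\rho|^2=1+O(\rho),\qquad\Hess\rho=\rho^{-1}\Pi+O(1).
\]
Here $\Pi$ is the component of $g_0$ tangent to the $m$-dimensional links in the fibers.

Put $\gamma=1-1/n$. By \eqref{eq-conf}, there is a constant $C\ge n$, independent of $s$ and of $0<\tau\le1$, such that near $Z$
\begin{equation}\label{eq-Q}
Q_{g_s}(\tau\rho^\gamma)\ge\tau\gamma\rho^{\gamma-2}\bigl(m-(n-1)(1-\gamma)-C\rho^\gamma\bigr)g_s.
\end{equation}
We have $m-(n-1)(1-\gamma)>2$ and $\gamma\ge3/4$. Choose $\rho_0<1$ so that all of the above holds for $\rho\le3\rho_0$, with $C\rho^\gamma\le1/4$ there. Then the right side of \eqref{eq-Q} is at least $\tau\rho^{\gamma-2}g_s$.

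Let $u=\tau\chi(\rho/\rho_0)\rho^\gamma$. Fix $\tau$ so small that $e^{-2u}g$ has $\Ric>0$ on $\{\rho\ge2\rho_0\}$. Since $\gamma<1$, we can then fix $s<\rho_0/3$ so small that, for $0<\rho\le3s$,
\begin{equation}\label{eq-s}
\tau\rho^{\gamma-2}>|\Ric(g_s)|\qquad\text{and}\qquad\tau\rho^{\gamma-2}>C_0+1.
\end{equation}
As $g_s=g$ for $\rho\ge3s$, the invariant metric $e^{-2u}g_s$ has $\Ric>0$ on all of $X\setminus Z$. It equals $e^{-2u}g_0$ for $\rho\le2s$.

\medskip
\emph{Step 2: opening the angle.} Choose a defining function $t$ on $X\setminus Z$ which equals $|w|/\rho$ for $\rho\le2s$. Apply Lemma \ref{lem-open} to $e^{-2u}g_s$ with $K=\{\rho\ge s\}$. For small $\eps$ we obtain a metric on $X(l)\setminus Z$ with $\Ric>0$ on $K$. For $\rho\le2s$ it is
\[
e^{-2u}\bigl(g_Z\oplus(d\rho^2+\rho^2h_\eps)\bigr).
\]
On $\{0<\rho\le s\}$ we replace it by $e^{-2u}(g_Z\oplus g_F)$, where
\[
g_F=d\rho^2+W(\rho)^2h_\eps,\qquad W(\rho)=\rho\bigl(1-\sqrt\eps\,\chi(4\rho/s)\bigr).
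\]
This changes nothing for $\rho\ge3s/4$. For $\rho\le s/2$, the metric $g_F$ is the cone over $a_\eps^2h_\eps$, so $\Ric(g_F)\ge0$ by Proposition \ref{prop-model}. On $[s/2,s]$ we have $W\to\rho$ in $C^2$ as $\eps\to0$, and $\Ric(h_\eps)\ge(m-1-O(\eps))h_\eps$. By \eqref{eq-cyl}, $\Ric(g_F)\ge-g_F$ there for small $\eps$. The metric $h_\eps$ is at most the round metric of $L_l$, and $W\le1$. So Lemma \ref{lem-bundle} gives
\[
\Ric(g_Z\oplus g_F)\ge-(C_0+1)(g_Z\oplus g_F).
\]
By the same lemma, $\Hess\rho$ has the eigenvalue $W'/W$ with multiplicity $m$, and its other eigenvalues vanish. Since $\rho W'/W\to1$ uniformly, \eqref{eq-Q} holds for $g_Z\oplus g_F$ with an additional error at most $1/4$ in the bracket when $\eps$ is small. Hence
\[
Q_{g_Z\oplus g_F}(u)\ge\tau\rho^{\gamma-2}(g_Z\oplus g_F).
\]
By \eqref{eq-s}, our metric has $\Ric>0$ on all of $X(l)\setminus Z$. Fix such an $\eps$, small enough for Proposition \ref{prop-model}.

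\medskip
\emph{Step 3: inserting the blow-up.} Let $g_Y$ be a $G$-invariant metric on $Y_l$ which fills $a_\eps^2h_\eps$. Let $f$ be the solution of $\Delta f=1$ on $Y_l$ with zero boundary values. It is $G$-invariant by uniqueness. For small $s_1<s/2$, give $P\times_GY_l$ the metric
\[
e^{-2u_1}(g_Z\oplus s_1^2g_Y),\qquad u_1=\tau s_1^\gamma+s_1f.
\]
With respect to $g_Z\oplus s_1^2g_Y$, we have $|du_1|=O(1)$ and $\Delta u_1=1/s_1$. The tensor $\Hess u_1$ is vertical and of size $O(1/s_1)$. It is therefore dominated by the Ricci tensor of the fibers, which is at least a positive multiple of $1/s_1^2$. By Lemma \ref{lem-bundle} and \eqref{eq-conf}, the Ricci tensor of the conformal metric is at least $(1/s_1-O(1))(g_Z\oplus s_1^2g_Y)$, which is positive for small $s_1$.

The boundary of $P\times_GY_l$ is isometric to the inner boundary of the region $\{\rho\ge s_1\}$ of Step 2. Up to a positive factor, the sum of the two second fundamental forms is
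\[
\bigl(0\oplus s_1(\II_Y-a_\eps^2h_\eps)\bigr)+\bigl(\tau\gamma s_1^{\gamma-1}-\partial_{\mathbf n}f\bigr)\bigl(g_Z\oplus s_1^2a_\eps^2h_\eps\bigr),
\]
where $\II_Y$ and $\mathbf n$ refer to $g_Y$. The first term is nonnegative, and the second is positive definite for small $s_1$. By Lemma \ref{lem-glue}, the orbifold
\[
X'=\bigl(X(l)\setminus\{\rho<s_1\}\bigr)\cup(P\times_GY_l)
\]
has a metric with $\Ric>0$ which agrees with $g$ near the boundary. It is invariant under the circle, which acts on the new piece through the central factor $S^1$ of $G$.

\medskip
\emph{Step 4: the singularities of $X'$.} Let $E=\{w=0\}\subset Y_l$, and let $D'$ be the union of $D\setminus\{\rho<s_1\}$ and $P\times_GE$. The action \eqref{eq-Y} is free where $w\ne0$, so $X'\setminus D'$ is a manifold.

The orbifold $E$ is the quotient of $S^{2c-1}\times\DD$ by the circle action with weights $(q_1,\dots,q_c,-p)$, which is effective by \eqref{eq-weights}. Let $\Z_{p'}$ be the stabilizer of $(z,y)$ for this action. It acts faithfully on the slice. The stabilizer of $(z,0,y)$ for \eqref{eq-Y} is $\Z_{p'l}$. Its generator acts on that slice with order $p'$ and on $w$ by $e^{2\pi i/(p'l)}$. Thus $X'$ is an $l$-edge orbifold. Since $z\ne0$, the order $p'$ divides some $q_j<p$. So $X'$ has height less than $p$, and in case (b) all orders are still odd.

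It remains to extend the complex structure in case (a). Near $Z$, the connection splits $TD\oplus\R^j$ into the pull-back of $TZ\oplus\R^j$ and the vertical bundle, both of which are complex. The resulting complex structure agrees with $J$ along $Z$. After a homotopy, we may assume that it equals $J$ on the tube $\{\rho\le s\}$. Now $E$ is a domain in the complex orbifold
\[
\bigl((\C^c\setminus\{0\})\times\C\bigr)/\C^*,
\]
with the same weights. Setting $y=1$ identifies $E\setminus\{y=0\}$, holomorphically and $G$-equivariantly, with the punctured unit ball of $\C^c/\Z_p$. On the boundary this is the identification used in the gluing. So the vertical complex structure extends over $P\times_GE$, and $X'$ is admissible. This completes the induction.
\end{proof}

We can now prove the two general statements of the introduction.

\begin{proposition}[Proposition \ref{prop-bound}]
Suppose that $(N,g)$ has an admissible $S^1$-action satisfying \eqref{eq-H}. Then $N$ is the strictly convex boundary of a compact manifold with $\Ric>0$, and the induced metric on $N$ is joined to $g$ by a path of metrics with $\Ric>0$.
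\end{proposition}

\begin{proof}
Let $n=\dim N+1$, let $p$ be the largest order of an isotropy group, and put $k=k(n,p)$. Let $X=(N\times\DD)/S^1$ be the Riemannian orbifold of Lemma \ref{lem-disk}, and let $D=N/S^1$ be its zero section. The action on $N$ induces an isometric action on $X$. Since $[\zeta^k\cdot x,w]=[x,\zeta w]$, its generator is $\partial_\vartheta$, where $w=re^{i\vartheta/k}$.

The circle acts freely on $N\times(\DD\setminus\{0\})$, so $X\setminus D$ is a manifold. If $x\in N$ has isotropy group $\Z_{p'}$, then $(x,0)$ has stabilizer $\Z_{p'k}$. Its generator acts on $w$ by $e^{2\pi i/(p'k)}$. It acts on the slice at $x$ with order exactly $p'$, because $N$ is connected and the action is effective. Hence $X$ is a $k$-edge orbifold of height $p$. It is admissible, since $TN$ is the pull-back of $TD\oplus\R$. Now apply Proposition \ref{prop-resolve}, which does not change the metric near the boundary.
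\end{proof}

\begin{theorem}[Theorem \ref{thm-main}]
Suppose that $(N,g)$ has an admissible $S^1$-action satisfying \eqref{eq-H}. Let $g'$ be any metric joined to $g$ by a path of metrics with $\Ric>0$. Then $(N,\delta^2g')$ occurs at infinity for every sufficiently small $\delta>0$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem-neck}(2) with the trivial group, the manifold of Proposition \ref{prop-bound} fills $\delta^2g'$ for all small $\delta$. For small $\delta$ we also have $\Ric(\delta^2g')>(\dim N-1)\,\delta^2g'$. So Lemma \ref{lem-neck}(3) applies.
\end{proof}

\section{Applications}\label{sec-app}

In this section we check the hypotheses of Theorem \ref{thm-main} in the cases listed in the introduction. A circle action with finite kernel is replaced by the effective action of the quotient circle.

\begin{theorem}[Theorem \ref{thm-spaceform}]
Let $n\ge3$ and let $\Gamma\subset O(n)$ be a finite group acting freely on $S^{n-1}$. If $\Gamma\subset SO(n)$, then $S^{n-1}_\delta/\Gamma$ occurs at infinity for every sufficiently small $\delta>0$. Otherwise it does not occur at infinity for any $\delta$.
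\end{theorem}

\begin{proof}
Let $n=2d$. By the classification of fixed-point-free representations \cite[Chapter 7]{W}, every finite subgroup of $O(2d)$ acting freely on $S^{2d-1}$ is conjugate to a subgroup of $U(d)$. So we may assume that $\Gamma\subset U(d)\subset SO(n)$. The Hopf action descends to an isometric action without fixed points on $N=S^{2d-1}/\Gamma$. It preserves the complex structure of $TN\oplus\R=(S^{2d-1}\times\C^d)/\Gamma$, so it is admissible. Condition \eqref{eq-H} holds because $\Ric(v,v)=(2d-2)|v|^2\ge2|v|^2$ and $R(v,U,U,v)\le|v|^2$. Thus Theorem \ref{thm-main} applies.

If $n$ is odd, then $\Gamma$ is trivial or equal to $\{\pm1\}$. In the first case, a small ball in a round $S^n$ and Lemma \ref{lem-neck}(2) and (3) give the result. In the second case, $\Gamma\not\subset SO(n)$ and the quotient is $\R P^{n-1}$. It has Euler characteristic one, so it bounds no compact manifold and cannot occur at infinity.
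\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-examples}]
(1) Let $m=\dim N$, and write $g=g^T+\eta^2$, where $\eta$ is the contact form and $g^T$ is the transverse K\"ahler metric. For $0<b\le1$, let $g_b=g^T+b^2\eta^2$, and let $U$ be the $g_b$-unit vector along the Reeb field. The form $d\eta$ is twice the transverse K\"ahler form. So \eqref{eq-KK} and O'Neill's formula give, for $v\in\ker\eta$,
\begin{gather*}
\Ric(U,U)=(m-1)b^2,\qquad\Ric(v,U)=0,\\
\Ric(v,v)=\Ric^T(v,v)-2b^2|v|^2,\qquad R(v,U,U,v)=b^2|v|^2.
\end{gather*}
The assumption $\Ric(g)>0$ says that $\Ric^T>2g^T$. Hence every $g_b$ has $\Ric>0$, and $g_{1/2}$ satisfies \eqref{eq-H}.

The closure of the Reeb flow is a torus. It preserves $g_{1/2}$ and the complex structure of $TN\oplus\R=\ker\eta\oplus\R^2$. Since \eqref{eq-H} is an open condition, it also holds for a periodic vector field in the Lie algebra of this torus which is close enough to the Reeb field. This field generates an admissible action. Apply Theorem \ref{thm-main} to $g_{1/2}$, with $g'=g$.

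(2) The manifold is orientable by Synge's theorem, and \eqref{eq-H} holds. By the local normal form \cite[Proposition 1.1]{AC}, each exceptional orbit has a neighborhood equivariantly diffeomorphic to $S^1\times\C^d$ with a linear action. There are finitely many such orbits, so condition (a) of admissibility holds.

(3) Let a circle subgroup of $K$ act on $\Gamma\backslash K$ from the right. This action is isometric and has no fixed point. In the left-invariant trivialization, it acts on the tangent bundle through the adjoint representation. A real representation of the circle is complex after adding a trivial summand, so the action is admissible. For $v\ne0$, the Jacobi operator $-\frac14\operatorname{ad}_v^2$ is nonnegative and has rank at least two. Its trace therefore exceeds its largest eigenvalue, which gives \eqref{eq-H}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-orbifold}]
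Each singular point has a neighborhood $B^n/\Gamma$, where $\Gamma$ acts freely on $S^{n-1}$. Since $n$ is even, Theorem \ref{thm-spaceform} provides $\delta>0$ and a manifold $M_\Gamma$ with $\Ric\ge0$ whose end is the cone over $S^{n-1}_\delta/\Gamma$. Using a cutoff in normal coordinates, change the orbifold metric so that near each singular point it equals the corresponding cone metric. The new metric is bi-Lipschitz to the old one. Its Ricci curvature is bounded below on the regular part, because it is nonnegative near the singular points and the rest is compact.

Now replace the tip of each cone by a compact piece of $M_\Gamma$, with lengths multiplied by $\lambda$. For small $\lambda$ the metrics agree exactly on the overlap. We obtain closed manifolds with uniform lower bounds on the Ricci curvature and the volume. As $\lambda\to0$, the diameters of the inserted pieces tend to zero, and these manifolds converge to the orbifold with its new metric.
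\end{proof}

\end{document}
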